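# Total positivity and real Schubert calculus: the secant, monotone and Grassmann convexity conjectures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a Schubert problem with nonzero intersection number on a type A flag manifold. We prove that all its solutions are real and transverse if the reference flags form a totally positive tuple and the descent sets of the conditions first rise and then fall. We deduce the secant, monotone and monotone secant conjectures in full, with any convex curve in place of the rational normal curve. This includes a short new proof of the Mukhin–Tarasov–Varchenko theorem. The same method proves the Grassmann convexity conjecture, and reality on minuscule varieties, including those of types $E_6$ and $E_7$.

## 1. Introduction

Schubert structure constants count points in intersections of Schubert varieties. Yu [Yu] recently computed the two-row Schur times Schubert constants using chains in the $k$-Bruhat order and totally nonnegative matrices. We use these two ingredients to study the points themselves. The question, which has driven real Schubert calculus since the 1990s, is for which explicit flags the points are all real and distinct.

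### 1.1. Setting

Fix a nonempty set $\mathbf a\subseteq\{1,\dots,n-1\}$. Let $X=\mathrm{Fl}(\mathbf a)$ be the variety of flags $F=(F_k)_{k\in\mathbf a}$ in $\mathbb C^n$, with $\dim F_k=k$. A *Schubert condition* is a permutation $w\in S_n$ whose descent set $\mathrm{Des}(w)$ lies in $\mathbf a$. It is *Grassmannian* if it has at most one descent. For a complete flag $A$, the Schubert variety
$$X_w(A)=\{F:\ \dim(F_k\cap A_j)\ge\#\{i\le k: w(i)>n-j\}\ \text{ for all }k,j\}$$
has codimension $\ell(w)$. We write $\sigma_w$ for its class.

For $\mathbf w=(w_1,\dots,w_m)$ and $\mathbf A=(A^1,\dots,A^m)$, put
$$|\mathbf w|=\sum_i\ell(w_i),\qquad X_{\mathbf w}(\mathbf A)=\bigcap_i X_{w_i}(A^i).$$
If $|\mathbf w|=\dim X$, we call $\mathbf w$ a *Schubert problem* and write $d(\mathbf w)=\int_X\prod_i\sigma_{w_i}$.

For sets of integers, write $D\le D'$ if $a\le b$ for all $a\in D$ and $b\in D'$.

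**Definition.** The sequence $\mathbf w$ is *unimodal* if for some $0\le r\le m$,
$$\mathrm{Des}(w_i)\le \mathrm{Des}(w_j)\quad(i<j\le r),\qquad \mathrm{Des}(w_i)\ge \mathrm{Des}(w_j)\quad(r<i<j).$$
No comparison is made between the two runs. The sequence is *monotone* if one can take $r=0$ or $r=m$.

On a Grassmannian every sequence is monotone. The structure constant $c_{u,v}^w=d(u,v,w_0w)$ comes from a unimodal problem whenever $\mathrm{Des}(u)\le\mathrm{Des}(v)$, for arbitrary $w$.

Let $E$ be the standard flag, $E_k=\langle e_1,\dots,e_k\rangle$. Let $U$ be the group of real lower unitriangular matrices. Let $U_{>0}$ consist of those matrices in which every minor that is not identically zero on $U$ is positive.

**Definition** (see [Lu, FG]). The tuple $\mathbf A$ is *positive* if there are $h_i\in GL_n(\mathbb R)$ with
$$A^i=h_iE,\qquad h_i^{-1}h_{i+1}\in U_{>0}.$$

A *convex curve* is a $C^{n-1}$ map $\gamma:I\to\mathbb R^n$ on an interval such that every nonzero linear form has at most $n-1$ zeros along $\gamma$, counted with multiplicity. The basic example is the rational normal curve $(1,t,\dots,t^{n-1})$. A *generalized secant flag* along a subinterval is a flag whose subspaces are spanned by osculating subspaces of $\gamma$ at points of that subinterval. Secant flags and osculating flags are the two extreme cases.

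### 1.2. Previous results

To our knowledge, the best previous results are as follows.

* **Osculating flags.** B. and M. Shapiro conjectured that Schubert problems on Grassmannians have only real solutions when the flags osculate the rational normal curve at real points. Eremenko and Gabrielov [EG] proved this for $\mathrm{Gr}(2,n)$. Mukhin, Tarasov and Varchenko [MTV1, MTV2] proved reality and transversality in general, using the Gaudin model. Levinson and Purbhoo [LP] gave a topological proof, and Purbhoo [Pu] treated maximal orthogonal Grassmannians.
* **The secant conjecture** of Sottile [GP+] makes the same assertion for flags secant along disjoint intervals. Karp and Purbhoo [KP] proved its *divisor form*, in which the secant conditions have codimension one. They also proved the divisor form of Karp's positive refinement [Ka].
* **The monotone conjecture.** The Shapiro conjecture fails on flag manifolds [So1]. Ruffo, Sivan, Soprunova and Sottile [RSSS] conjectured that it holds for monotone sequences of Grassmannian conditions. This was known for certain two-step flag manifolds [EGSV], and for divisor conditions at suitably clustered points [So2].
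* **The monotone secant conjecture** [HH+] is the common extension of the last two. It was verified in over 768 million instances. The same paper states a version for generalized secant flags.
* **Total positivity.** B. and M. Shapiro also proposed versions for flags ordered by total positivity [So1, §4] and for flags osculating any convex curve. The first nontrivial case, $\mathrm{Gr}(2,4)$, is known. An earlier claimed counterexample for convex curves was withdrawn [SS2].
* **The Grassmann convexity conjecture** [SS1] is Theorem 3 below. Saldanha, B. Shapiro and M. Shapiro proved it for $k=2$ and $k=n-2$ [SSS1], and obtained a weaker bound for general $k$ [SSS2].

### 1.3. New results

**Theorem 1.** *Let $\mathbf w$ be unimodal and let $\mathbf A$ be positive.*

*(a) If $\mathbf w$ is a Schubert problem with $d(\mathbf w)>0$, then $X_{\mathbf w}(\mathbf A)$ consists of exactly $d(\mathbf w)$ points. All are real, and the intersection is transverse.*

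*(b) Suppose that $\mathbf w$ is monotone or consists of Grassmannian conditions, with no restriction on $|\mathbf w|$. Then every irreducible component of $X_{\mathbf w}(\mathbf A)$ has codimension $|\mathbf w|$, is generically a transverse intersection, and has Zariski dense real points. In particular, for such $\mathbf w$ part (a) also holds when $d(\mathbf w)=0$.*

**Theorem 2.** *Generalized secant flags of a convex curve along disjoint intervals, listed in order, form a positive tuple. Consequently the secant, monotone, monotone secant and generalized monotone secant conjectures are true, and they remain true for every convex curve.*

*For the curve $(1,t,\dots,t^{n-1})$, intervals in $(0,\infty)$ and a monotone Schubert problem, every subspace of every solution is totally positive: its Plücker coordinates are nonzero and have one sign.*

**Theorem 3.** *Let $\mathcal V$ be an $n$-dimensional space of real $C^{n-1}$ functions on an interval $I$, in which every nonzero function has at most $n-1$ zeros with multiplicity. For $1\le k<n$, the Wronskian of any $k$ linearly independent functions in $\mathcal V$ has at most $k(n-k)$ zeros in $I$, with multiplicity.*

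Theorem 3 applies to the solutions of any disconjugate linear differential equation of order $n$. Polynomials of degree less than $n$ show that the bound is sharp.

Theorem 4, in Section 6, extends the results to other Lie types. We give no new counting rule for Schur times Schubert coefficients. Section 7 shows that reality can fail for the positroid varieties that arise in that problem.

### 1.4. Method

A failure of transversality at a real point gives a linear relation among nilpotent matrices. We integrate this relation to a deformation of $\mathbf A$, defined for all real $t$, that keeps consecutive flags opposite. Such a deformation cannot leave the positive tuples. But it moves a positive coordinate as a nonconstant linear function of $t$, which is a contradiction.

This argument, in Sections 2 and 3, is the new step. The strategy of deducing reality from transversality and a degeneration governed by Monk's formula is due to Sottile [So1, So2]; see also [RSSS]. We use no earlier reality theorem.

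## 2. Rigidity of positive tuples

Complete flags $A,A'$ are *opposite* if $A_k\cap A'_{n-k}=0$ for all $k$. Let $N$ be the matrix with ones just below the diagonal and zeros elsewhere. We use two classical facts [Lu, §§2, 4, 5].

**(U1)** The set $U_{>0}$ is an open, connected subsemigroup of $U$. It is stable under conjugation by positive diagonal matrices, and contains $e^{tN}$ for all $t>0$.

**(U2)** An element $u$ of the closure of $U_{>0}$ belongs to $U_{>0}$ if and only if $uE$ is opposite to $E$.

The map $u\mapsto uE$ is a homeomorphism from $U$ onto an open set of real flags. Hence positive tuples form a nonempty open set of tuples of real flags. Subtuples of a positive tuple are positive, and any two of its members are opposite.

A flag can be inserted anywhere in a positive tuple. After $h_iE$, insert $h_ie^{\varepsilon N}E$ for small $\varepsilon>0$. Before $h_1E$, insert $h_1e^{-N}E$.

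The next lemma is a form of Lusztig's principle that positivity is an open and closed condition.

**Lemma 2.1.** *Let $\mathbf A(s)$ be a continuous family of tuples of real flags, with $s$ in an interval. Suppose that $A^1(s)=E$, that $A^m(s)$ is constant, and that $A^i(s)$ is opposite to $A^{i+1}(s)$ for all $i<m$ and all $s$. If*
$$A^i(s)=u_1(s)\cdots u_{i-1}(s)E\quad\text{for all } i,\qquad u_j(s)\in U_{>0},\tag{1}$$
*holds for one value of $s$, then it holds for every $s$.*

*Proof.* Let $S$ be the set of parameters at which an expression (1) exists. It is open because $U_{>0}$ is open.

For $s\in S$, the product $u=u_1(s)\cdots u_{m-1}(s)$ does not depend on $s$, since $uE=A^m$. The factors have nonnegative entries and unit diagonal. So each entry of $u_j(s)$ lies between $0$ and the corresponding entry of $u$.

Let $s_\nu\in S$ converge to $s$. After passing to a subsequence, each $u_j(s_\nu)$ converges to some $u_j$ in the closure of $U_{>0}$. By continuity, $A^i(s)=u_1\cdots u_{i-1}E$. Since $A^j(s)$ and $A^{j+1}(s)$ are opposite, so are $E$ and $u_jE$. By (U2), $u_j\in U_{>0}$. Thus $S$ is also closed. ∎

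For a complete or partial flag $F$, let $\mathfrak n(F)$ be the nilradical of its stabilizer in $\mathfrak{gl}_n$. It consists of the matrices that send each subspace of the flag, including $\mathbb C^n$, into the preceding one.

**Lemma 2.2 (Rigidity).** *Let $\mathbf A$ be positive and let $x_i\in\mathfrak n(A^i)$ be real matrices. For each $i$, let $g_i(t)$ be either $1+tx_i$ or $(1-tx_i)^{-1}$. If*
$$g_1(t)g_2(t)\cdots g_m(t)=1\qquad\text{for all }t\in\mathbb R,$$
*then every $x_i$ is zero.*

*Proof.* The case $m=1$ is clear. For $m\ge2$ it suffices to prove $x_1=0$, since we may then delete $A^1$ and use induction. Change basis so that $h_1=1$. Then $A^1=E$, and $x_1$ is strictly upper triangular.

Each $g_i(t)$ is a unipotent polynomial matrix that fixes $A^i$. Define
$$A^i(t)=g_1(t)\cdots g_{i-1}(t)A^i=g_1(t)\cdots g_i(t)A^i .$$
The first expression gives $A^1(t)=A^1$, and the second gives $A^m(t)=A^m$. The pair $(A^i(t),A^{i+1}(t))$ is the image of $(A^i,A^{i+1})$ under the single matrix $g_1(t)\cdots g_i(t)$, so it is an opposite pair.

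Lemma 2.1 therefore gives $A^2(t)\in U_{>0}E$ for every real $t$. In particular, each subspace of $A^2(t)$ has positive Plücker coordinates $p_I$.

Let $E'$ be the flag with $E'_k=\langle e_{n-k+1},\dots,e_n\rangle$. A flag opposite to $E$ equals $vE'$ for a unique upper unitriangular matrix $v$. Its entries are ratios of Plücker coordinates:
$$v_{ab}=\frac{p_{\{a,\,b+1,\dots,n\}}}{p_{\{b,\,b+1,\dots,n\}}}\qquad(a<b).$$
Write $A^2=vE'$. Then $A^2(t)=g_1(t)vE'$, so all entries of $g_1(t)v$ above the diagonal are positive for every real $t$.

Suppose $x_1\ne0$, and choose $(x_1)_{ab}\neq0$ with $b-a$ minimal. Higher powers of $x_1$ do not contribute in position $(a,b)$, and
$$(g_1(t)v)_{ab}=v_{ab}+t\,(x_1)_{ab}.$$
This is negative for some $t$, a contradiction. ∎

## 3. Transversality at real points

For $D\subseteq\mathbf a$ and $F\in X$, let $F_D=(F_k)_{k\in D}$. Given a complete flag $A$, stratify $X$ by the preimages of the Schubert cells of $\mathrm{Fl}(D)$ relative to $A$. We call these smooth subvarieties the *$(A,D)$-strata*. If $\mathrm{Des}(w)\subseteq D$, then $X_w(A)$ is the union of one stratum of codimension $\ell(w)$, which is open in it, and strata of larger codimension.

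Let $\mathfrak p(F)$ be the stabilizer of $F$ in $\mathfrak{gl}_n$. Its orthogonal complement for the trace form is $\mathfrak n(F)$. Thus $T_FX=\mathfrak{gl}_n/\mathfrak p(F)$ and $T_F^*X=\mathfrak n(F)$. The $(A,D)$-stratum through $F$ has tangent space $(\mathfrak p(A)+\mathfrak p(F_D))/\mathfrak p(F)$. Its conormal space is therefore
$$\mathfrak n(A)\cap\mathfrak n(F_D).\tag{2}$$

**Proposition 3.1.** *Let $\mathbf A$ be positive. Let $\mathbf w$ be unimodal, or a cyclic rotation of a unimodal sequence, and put $D_i=\mathrm{Des}(w_i)$. There is a Zariski open set $X^{\mathrm{tr}}\subseteq X$, containing every real point, on which the $(A^i,D_i)$-strata for $i=1,\dots,m$ meet transversally.*

*Proof.* By (2), transversality at $F$ means that the linear system
$$x_1+\dots+x_m=0,\qquad x_i\in\mathfrak n(A^i)\cap\mathfrak n(F_{D_i})\tag{3}$$
has only the zero solution. Its solution space is the kernel of a map of vector bundles on $X$, so this condition is open in $F$.

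Let $F$ be real. The system is then defined over $\mathbb R$, so it suffices to consider a real solution. If $D_i$ is empty, then $x_i=0$. Otherwise
$$\operatorname{im}x_i\subseteq F_{\max D_i},\qquad F_{\min D_i}\subseteq\ker x_i .$$
It follows that $x_jx_i=0$ whenever $D_i\le D_j$.

Suppose that $\mathbf w$ is unimodal, with $r$ as in the definition. All terms of degree at least two vanish in the following products:
$$(1-tx_r)\cdots(1-tx_1)=1-t\sum_{i\le r}x_i,$$
$$(1+tx_{r+1})\cdots(1+tx_m)=1+t\sum_{i>r}x_i .$$
The right sides are equal by (3). Hence
$$(1-tx_1)^{-1}\cdots(1-tx_r)^{-1}(1+tx_{r+1})\cdots(1+tx_m)=1 .$$
Such an identity remains true when its factors are cyclically rotated. In either case of the proposition, Lemma 2.2 gives $x_i=0$ for all $i$. ∎

Comparing codimensions of strata gives the following.

**Corollary 3.2.** *Under the same hypotheses:*

1. *Every component of $X_{\mathbf w}(\mathbf A)$ that meets $X^{\mathrm{tr}}$ has codimension $|\mathbf w|$.*
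2. *If $|\mathbf w|>\dim X$, then $X_{\mathbf w}(\mathbf A)$ has no real point.*
3. *If $|\mathbf w|=\dim X$, then each real point of $X_{\mathbf w}(\mathbf A)$ lies in the open stratum of every $X_{w_i}(A^i)$ and is an isolated, transverse point of the intersection.*

## 4. Proof of Theorem 1

Call $\mathbf A$ *general* if every intersection of Schubert cells, one for each $A^i$, is transverse. By Kleiman's theorem [Kl], this holds on a dense Zariski open set of tuples. Positive tuples form a nonempty open set of real tuples, so general positive tuples exist.

We also use a standard fact from intersection theory [Fu, Chapters 7–8]. Each component of an intersection of subvarieties of a smooth variety has at most the expected codimension. If all components have the expected codimension, the product of the classes is a combination of the components with positive integer coefficients. In particular, a Schubert problem with finitely many solutions has at most $d(\mathbf w)$ of them.

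**Lemma 4.1.** *For a unimodal Schubert problem $\mathbf w$, the number of real points of $X_{\mathbf w}(\mathbf A)$ is the same for all positive $\mathbf A$.*

*Proof.* We may take $h_1=1$, so that the tuples are parametrized by the connected set $U_{>0}^{m-1}$. By Corollary 3.2(3) and the implicit function theorem, each real solution continues to a unique nearby real solution when the parameters vary slightly. No other real solution can appear, because $X(\mathbb R)$ is compact and Schubert conditions are closed. The number is thus locally constant. ∎

Call this number $\rho(\mathbf w)$, and put $\delta(\mathbf w)=d(\mathbf w)-\rho(\mathbf w)$. Evaluating at a general positive tuple shows that $\delta(\mathbf w)\ge0$. We will prove $\delta(\mathbf w)=0$.

For $k\in\mathbf a$, let $s_k$ be the simple transposition $(k,k+1)$. Let $M_k(w)$ be the set of covers of $w$ in the $k$-Bruhat order. These are the Schubert conditions $v$ that cover $w$ in Bruhat order and satisfy $v\{1,\dots,k\}\ne w\{1,\dots,k\}$. Monk's formula [Mo] states that
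$$\sigma_w\sigma_{s_k}=\sum_{v\in M_k(w)}\sigma_v .\tag{4}$$
The left side is pulled back from $\mathrm{Fl}(\mathrm{Des}(w)\cup\{k\})$. Hence
$$\mathrm{Des}(v)\subseteq\mathrm{Des}(w)\cup\{k\}\qquad\text{for }v\in M_k(w).\tag{5}$$

**Lemma 4.2.** *Let $\mathbf w$ be a Schubert problem with $w_{j+1}=s_k$. For $v\in M_k(w_j)$, let $\mathbf w^v$ be obtained by replacing the two entries $w_j,s_k$ by the single entry $v$. If $\mathbf w$ and all the $\mathbf w^v$ are unimodal, then*
$$\delta(\mathbf w)=\sum_{v\in M_k(w_j)}\delta(\mathbf w^v).$$

*Proof.* By (4), it suffices to prove the same identity for $\rho$. Choose a general positive tuple $\mathbf A'=(A^i)_{i\ne j+1}$ with $h_j=1$. Inserting $A^{j+1}=e^{\varepsilon N}E$ gives a positive tuple for small $\varepsilon>0$.

Put $T=\{n-k+1,\dots,n\}$. Write $\Sigma I$ for the sum of the elements of a set $I$, and $\Delta_{T,I}$ for the minor with rows $T$ and columns $I$. The divisor $X_{s_k}(E)$ is given by $p_T(F_k)=0$. By the Cauchy–Binet formula, $X_{s_k}(e^{\varepsilon N}E)$ is given by
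$$\sum_I(-\varepsilon)^{\Sigma T-\Sigma I}\,\Delta_{T,I}(e^N)\,p_I(F_k)=0 .$$
All the minors $\Delta_{T,I}(e^N)$ are positive by (U1).

Let $J=\{n+1-w_j(i):i\le k\}$. On $X_{w_j}(E)$, the coordinate $p_I$ vanishes unless $I\le J$ componentwise. So for $\varepsilon\neq0$ the divisor is cut out on $X_{w_j}(E)$ by
$$f_\varepsilon=\sum_{I\le J}(-\varepsilon)^{\Sigma J-\Sigma I}\,\Delta_{T,I}(e^N)\,p_I .$$
This is polynomial in $\varepsilon$, and $f_0$ is a nonzero multiple of $p_J$.

The zero set of $p_J$ on $X_{w_j}(E)$ is the union of the cells indexed by $v\ge w_j$ with $v\{1,\dots,k\}\ne w_j\{1,\dots,k\}$. It has pure codimension one in $X_{w_j}(E)$ or is empty. It therefore equals $\bigcup_{v\in M_k(w_j)}X_v(E)$.

Consider
$$Z=\{(F,\varepsilon)\in X\times\mathbb C:\ F\in X_{w_i}(A^i)\text{ for }i\ne j+1,\ \ f_\varepsilon(F)=0\}.$$
Every component of $Z$ has dimension at least one. For $\varepsilon\ne0$, the fibre $Z_\varepsilon$ is the solution set of $\mathbf w$. The fibre $Z_0$ is the union of the sets $X_{\mathbf w^v}(\mathbf A')$. Since $\mathbf A'$ is general, this union is disjoint. It has $\sum_v d(\mathbf w^v)=d(\mathbf w)$ points, of which $\sum_v\rho(\mathbf w^v)$ are real.

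Choose small disjoint coordinate balls around these points, permuted by complex conjugation. For small $\varepsilon$, the projective variety $Z_\varepsilon$ lies in their union. It is therefore finite, and has at most $d(\mathbf w)$ points.

Through each point of $Z_0$ there is a curve in $Z$, and $\varepsilon$ is nonconstant on it. By the open mapping theorem, each ball contains a point of $Z_\varepsilon$ for all small $\varepsilon$. So each ball contains exactly one. For real $\varepsilon$, this point is real exactly when the centre of its ball is real. Thus $\rho(\mathbf w)=\sum_v\rho(\mathbf w^v)$. ∎

To split a condition, we use the following observation.

**Lemma 4.3.** *If $k\in\mathrm{Des}(w)$, there is a permutation $w^-$ with $w\in M_k(w^-)$ and $\mathrm{Des}(w^-)\subseteq\mathrm{Des}(w)$.*

*Proof.* Since $k$ is a descent, $w\{1,\dots,k\}\ne\{1,\dots,k\}$. So this set contains some value $a+1$ but not $a$, where $a\ge1$. Exchange these two values to obtain $w^-$. This removes one inversion and creates none. ∎

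**Proposition 4.4.** *Every unimodal Schubert problem has $\delta(\mathbf w)=0$.*

*Proof.* Identity conditions can be deleted without changing $d$ or $\rho$.

First suppose that $w_2,\dots,w_m$ are simple transpositions, and use induction on $m$. If $m=1$, the Schubert variety is a single real point. Otherwise, merge the first two entries. Each resulting problem is unimodal:

* If the first run has at least two entries, this follows from (5).
* If not, the merged entry can be taken as the whole first run.

Lemma 4.2 and induction give $\delta(\mathbf w)=0$.

Now let $\mathbf w$ be any unimodal problem, and suppose that $\ell(w_j)\ge2$. Take $k=\max\mathrm{Des}(w_j)$ if $j\le r$, and $k=\min\mathrm{Des}(w_j)$ if $j>r$. Replace $w_j$ by the pair $w_j^-,s_k$, using Lemma 4.3. The new problem $\widetilde{\mathbf w}$ is unimodal. By (5), so are all the problems $\widetilde{\mathbf w}^{\,v}$, and one of them is $\mathbf w$.

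Since $\delta\geq0$, Lemma 4.2 gives $\delta(\mathbf w)\le\delta(\widetilde{\mathbf w})$. Repeating this step leads to a problem consisting of simple transpositions, for which $\delta=0$. ∎

*Proof of Theorem 1(a).* We now know that $X_{\mathbf w}(\mathbf A)$ has $d=d(\mathbf w)$ real points, all isolated and transverse. It remains to exclude further components.

Let $Y$ be the variety of $m$-tuples of complete flags, and put
$$\mathcal I=\{(F,\mathbf B)\in X\times Y:\ F\in X_{\mathbf w}(\mathbf B)\}.$$
This is a bundle over $X$ whose fibre is a product of Schubert varieties. So it is irreducible, of dimension $\dim Y$. The projection $\mathcal I\to Y$ is proper and generically finite of degree $d>0$.

In its Stein factorization $\mathcal I\to Y'\to Y$, the first map has connected fibres. The second is a finite map of degree $d$ from an irreducible variety onto a smooth variety, so its fibres have at most $d$ points. Hence $X_{\mathbf w}(\mathbf A)$ has at most $d$ connected components. The $d$ isolated real points account for all of them. ∎

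*Proof of Theorem 1(b).* We use induction on $L=|\mathbf w|$. The case $L=0$ is clear. For $L>0$, replace one nonidentity entry $w_j$ by $w_j^-$. The resulting sequence $\mathbf w^-$ satisfies the same hypotheses.

Let $W$ be a component of $X_{\mathbf w}(\mathbf A)$. It lies in a component $W^-$ of $X_{\mathbf w^-}(\mathbf A)$. By induction, $W^-$ has codimension $L-1$ and contains a real point. By Corollary 3.2(1), $W^-$ is not contained in $X_{\mathbf w}(\mathbf A)$. Hence $W\ne W^-$, and $W$ has codimension exactly $L$. This holds for every component $W$.

Let $e=\dim W$. The class $\sum_{k\in\mathbf a}\sigma_{s_k}$ is ample, so there are $k_1,\dots,k_e$ with
$$[W]\,\sigma_{s_{k_1}}\cdots\sigma_{s_{k_e}}>0.\tag{6}$$
Insert $s_{k_1},\dots,s_{k_e}$ into $\mathbf w$ to obtain a unimodal Schubert problem $\widehat{\mathbf w}$. If $\mathbf w$ is monotone, let the new conditions form the other run. If $\mathbf w$ consists of Grassmannian conditions, sort them into the first run. Insert flags at the same places to obtain a positive tuple $\widehat{\mathbf A}$.

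Every component of $X_{\mathbf w}(\mathbf A)$ contributes nonnegatively to $d(\widehat{\mathbf w})$, and $W$ contributes positively. So part (a) applies to $\widehat{\mathbf w}$. By (6), some solution of $\widehat{\mathbf w}$ lies on $W$. This solution is real, and by Corollary 3.2(3) the original intersection is smooth and transverse there. Near it, the real points of $W$ form a manifold of dimension $e$. They are therefore Zariski dense in $W$. ∎

## 5. Convex curves

### 5.1. Secant flags are positive

Let $\gamma$ be a convex curve. For $\mathbf t=(t_1,\dots,t_{n-1})\in I^{n-1}$, with repetitions allowed, define a flag $S(\mathbf t)$ by divided differences:
$$S(\mathbf t)_j=\langle\gamma[t_1],\ \gamma[t_1,t_2],\ \dots,\ \gamma[t_1,\dots,t_j]\rangle .$$
Convexity says that the values and derivatives of $\gamma$ prescribed by any multiset of at most $n$ points are linearly independent. This has three consequences:

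* $S(\mathbf t)$ is a complete flag, and it depends continuously on $\mathbf t$.
* Every generalized secant flag has this form, since nested proper subspaces must come from nested multisets.
* $S(\mathbf t)$ and $S(\mathbf t')$ are opposite if $\mathbf t$ and $\mathbf t'$ have no entry in common.

Let $\mathcal C$ be the set of tuples $(\mathbf t^1,\dots,\mathbf t^m)$ in which every entry of $\mathbf t^i$ is smaller than every entry of $\mathbf t^{i+1}$. It is convex. We may assume $m\ge2$.

Along any path in $\mathcal C$, the flags $S(\mathbf t^i)$ remain pairwise opposite. The group $GL_n(\mathbb R)$ acts transitively on opposite pairs of real flags. By path lifting, we can apply a continuous family of matrices that keeps the first and last flags fixed. Lemma 2.1 then shows that if one point of $\mathcal C$ gives a positive tuple, all points do.

To find one such point, fix $t_0$ in the interior of $I$. Choose coordinates in which the matrix
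$$M(t)=(\gamma(t),\gamma'(t),\dots,\gamma^{(n-1)}(t))$$
is the identity at $t_0$. The osculating flag at $t$ is $M(t)E$. With $\tau=\mathrm{diag}(1,\varepsilon,\dots,\varepsilon^{n-1})$, Taylor's theorem gives
$$\tau^{-1}M(t_0+\varepsilon s)\,\tau\longrightarrow e^{sN}\qquad(\varepsilon\to0).$$
The tuple $(e^NE,e^{2N}E,\dots,e^{mN}E)$ is positive, and positivity is open and $GL_n(\mathbb R)$-invariant. So the osculating flags at $t_0+\varepsilon,\dots,t_0+m\varepsilon$ form a positive tuple for small $\varepsilon>0$.

This proves the first assertion of Theorem 2. The conjectures allow disjoint intervals of $\mathbb{RP}^1$. A real Möbius transformation, which acts linearly on the rational normal curve, places their points of secancy in $\mathbb R$ in the required order. The conjectures now follow from Theorem 1.

### 5.2. Positivity of the solutions

Rescaling coordinates by positive numbers, we may take the curve to be $e^{tN}e_1$. Add osculating flags at $0$ and at a point beyond all the intervals. Lemma 2.1, with these two flags fixed, shows that the given flags have the form
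$$A^i=u_0u_1\cdots u_{i-1}E,\qquad u_j\in U_{>0}.\tag{7}$$
We prove the last assertion of Theorem 2 for every tuple of the form (7).

Let $F$ be a solution of a monotone problem $\mathbf w$, and let $k\in\mathbf a$. By Theorem 1, $F$ is real. For any $u\in U_{>0}$, the tuple $(u^{-1}E,A^1,\dots,A^m)$ is positive. The sequence $(s_k,w_1,\dots,w_m)$ is unimodal up to rotation, and its total length exceeds $\dim X$. Corollary 3.2(2) gives $F\notin X_{s_k}(u^{-1}E)$. With $T$ as in Lemma 4.2, this says
$$\sum_I\Delta_{T,I}(u)\,p_I(F_k)\ne0 .$$
Since $U_{>0}$ is connected, we may normalize the Plücker vector so that this sum is always positive.

Fix a $k$-set $J$. Replace $u$ by $\tau^{-1}u\tau$, where $\tau$ is diagonal with entries $s$ at the positions in $J$ and $1$ elsewhere. Up to a common positive factor, the term indexed by $I$ is multiplied by $s^{|I\cap J|}$. Letting $s\to\infty$ gives $p_J(F_k)\ge0$.

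Condition (7) is open, so the same conclusion holds for $gF_k$ for all $g\in GL_n(\mathbb R)$ near the identity. In a standard affine chart around $F_k$, each Plücker coordinate is, up to sign, a minor of the coordinate matrix. It is thus a nonzero harmonic polynomial that is nonnegative near $F_k$. By the minimum principle, it is positive at $F_k$. This completes the proof of Theorem 2. ∎

### 5.3. Proof of Theorem 3

Evaluation defines a convex curve $\gamma:I\to\mathcal V^*$. Let $V\subset\mathcal V$ be the span of the $k$ functions. At $t\in I$, let $a_1<\dots<a_k\le n-1$ be the orders of vanishing of the nonzero functions in $V$, and put
$$\mu(t)=\sum_{i=1}^k(a_i-i+1).$$

By Taylor's theorem, the Wronskian near $t$ equals $c\,(x-t)^{\mu(t)}(1+o(1))$. The constant $c$ is a nonzero multiple of the Vandermonde determinant of the $a_i$. So $\mu(t)$ is the multiplicity of $t$ as a zero.

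The number $\mu(t)$ is also the codimension of the Schubert cell of $V$ for the filtration by order of vanishing at $t$. Passing to annihilators, it is the codimension of the Schubert cell of $V^\perp\in\mathrm{Gr}(n-k,\mathcal V^*)$ relative to the osculating flag at $t$.

For $t_1<\dots<t_m$, the osculating flags form a positive tuple by §5.1. Since $V^\perp$ is real, Corollary 3.2(2) gives $\sum_i\mu(t_i)\le k(n-k)$. ∎

## 6. Other Lie types

Let $G$ be a split real simple group with a pinning and Borel subgroup $B$. Let $U^+$ and $U$ be the real points of the unipotent radicals of $B$ and of the opposite Borel subgroup. Define positive tuples in $G/B$ as before, using Lusztig's semigroup $U_{>0}$ and the base point $E=B$. Let $N$ be the sum of the negative Chevalley generators. The osculating flags $e^{t_iN}E$, for $t_1<\dots<t_m$, are an example.

**Theorem 4.** *Let $X=G/P$, where $P$ is a maximal parabolic subgroup with abelian unipotent radical. For a positive tuple of flags, Schubert cells meet transversally at every real point of $X$. The number of real solutions of a Schubert problem does not depend on the positive tuple.*

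*If $G$ is simply laced, then all solutions are real and transverse. This includes spinor varieties, even-dimensional quadrics, the Cayley plane and the Freudenthal variety.*

*Proof.* We use the following facts from [Lu].

* Statements (U1) and (U2) hold in $G$.
* Every element of the closure $U_{\ge0}$ is a product of at most $\ell(w_0)$ simple root elements $y_i(t)$ with $t\ge0$. The analogous statement holds for $U^+$.
* We have $U_{>0}E=U^+_{>0}E'$, where $E'$ is the opposite base point.

Let $\chi:U\to\mathbb R$ be the homomorphism with $\chi(y_i(t))=t$. On $U_{\ge0}$ it is proper and nonnegative, and it vanishes only at $1$. The same holds for $U^+$. Properness of $\chi$ replaces the bound on matrix entries in Lemma 2.1, so that lemma holds in $G$.

Use the Killing form in place of the trace form. A failure of transversality at a real point $F$ gives real elements $x_i\in\mathfrak n(A^i)\cap\mathfrak n(F)$, not all zero, with sum zero. Deleting initial flags, we may assume $x_1\ne0$. Since $\mathfrak n(F)$ is abelian,
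$$\exp(tx_1)\cdots\exp(tx_m)=1 .$$
The deformation in Lemma 2.2 then gives an element $v\in U^+$ such that $\exp(tx_1)v\in U^+_{>0}$ for all real $t$.

Let $x'$ be the nonzero component of $x_1$ of least height $h$. Conjugate by the torus element that scales every positive simple root vector by $s>0$. Put $t=\pm s^{-h}$ and let $s\to0$. It follows that both $\exp(x')$ and $\exp(-x')$ lie in $U^+_{\ge0}$. Hence $\chi(\exp x')=0$, so $x'=0$, a contradiction. This proves transversality at real points, and the proof of Lemma 4.1 applies unchanged.

Now let $G$ be simply laced, so that $X$ is minuscule. Chevalley's formula then has the form (4), with the sum over all Bruhat covers. The minuscule representation has a weight basis on which the Chevalley generators act by matrices with entries $0$ and $1$. Let $p_\mu$ be the dual coordinates and $\nu$ the lowest weight. The Schubert divisor for $e^{\varepsilon N}E$ has equation
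$$\sum_\mu c_\mu(-\varepsilon)^{\mathrm{ht}(\mu-\nu)}p_\mu=0,\qquad c_\mu>0 .$$

On the Schubert variety indexed by a weight $\mu_0$, only the coordinates with $\mu\ge\mu_0$ survive, and $p_{\mu_0}$ vanishes exactly on the boundary. These are the properties used in Lemma 4.2. Every nontrivial condition covers another condition, which replaces Lemma 4.3. No restriction on the order of the conditions is needed. The proofs of Proposition 4.4 and Theorem 1 now apply word for word. ∎

## 7. Unimodality cannot be dropped

In Yu's setting, a Schur times Schubert coefficient counts the points of a positroid variety that lie on a Schubert variety. Consider the positroid variety in $\mathrm{Gr}(2,4)$ with parallel classes $\{1,4\}$ and $\{2,3\}$. Its points are the planes
$$V=\langle ae_1+be_4,\ xe_2+ye_3\rangle .$$
Such a plane meets the osculating $2$-plane of $(1,t,t^2,t^3)$ at $t$ nontrivially exactly when
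$$ax\,t^4-2ay\,t^3+2bx\,t-by=0 .$$
Imposing this at $t=1$ and $t=2$, and eliminating $(a:b)$, gives
$$28x^2-39xy+14y^2=0 .$$
The discriminant is $-47$, so neither solution is real.

This positroid variety is the birational image of a Richardson variety in the complete flag variety [KLS]. We therefore obtain a Schubert problem $(u,s_2,s_2,w_0w)$ that has solutions but no real solution, although its flags osculate at $0,1,2,\infty$. Thus positivity of the flags does not suffice without a hypothesis on the descents.
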